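\documentclass[11pt,reqno]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Mp}{\widetilde{\mathrm{SL}}_2}
\newcommand{\FJ}{\mathrm{FJ}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\cW}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\tI}{\widetilde I}

\title{A Lifting from $\PGL_2$ to $E_8$ (quaternionic case)}
\author{Claude}
\date{Autonomous unpublished manuscript}

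\begin{document}

\begin{abstract}
We lift holomorphic cusp forms on $\PGL_2$ to cusp forms on the rank four form of $E_8$ over $\Q$, functorially for the commuting subgroups $\SL_2$ and $E_7$ of the dual group. The lift is defined by its Fourier coefficients, and its automorphy is proved with a Fourier-Jacobi functor and a converse theorem.

In particular, every Hecke eigenform of level one and weight $2k\geq 30$, with $k$ odd, lifts to a nonzero cuspidal quaternionic modular form on $E_8$ of level one and weight $k+13$, which is nontempered at every prime.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be the group of type $E_8$ over $\Q$ attached to the octonion division algebra. It has $\Q$-rank $4$, it splits over every $\Q_p$, and $G(\R)$ is the quaternionic real form. We construct cusp forms on $G$ from holomorphic cusp forms on $\PGL_2$. The lifting is the one predicted by Arthur's conjectures \cite{A89} for the map
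\begin{equation}\label{Arthur}
\SL_2(\C)\times \SL_2(\C)\longrightarrow \SL_2(\C)\times E_7(\C)\longrightarrow E_8(\C),
\end{equation}
where the first factor carries the parameter of the form on $\PGL_2$ and the second is principal in $E_7$. Liftings to smaller exceptional groups are usually obtained from a minimal representation. That method is not available here, since $E_8$ is not a member of a dual pair in a larger exceptional group.

To state the results, let $P=MN$ be the Heisenberg parabolic subgroup of $G$, and let $\nu$ be the character by which $M$ acts on the center of $N$. For a character $\chi$ of $\Q_v^\times$, let $I(\chi)$ be the representation of $G(\Q_v)$ obtained from $\chi\circ\nu$ by normalized induction. For $\ell\geq 28$, the representation $I(\sgn^\ell|\cdot|^{\ell-27/2})$ of $G(\R)$ contains a quaternionic representation $\Pi_\ell$ of weight $\ell$. The characters $\psi_\xi$ of $N(\Q)\backslash N(\A)$ are indexed by a $56$-dimensional space $W$, which carries a quartic form $q$.

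\begin{theorem}\label{Main}
Let $\tau$ be the cuspidal representation of $\PGL_2(\A)$ generated by a newform of weight $2k\geq 30$. Assume that $\epsilon(1/2,\tau)=-1$ and that $\tau_p$ is a principal series $\pi(\chi_p,\chi_p^{-1})$ for every prime $p$. Put
\[
\Pi=\Pi_{k+13}\otimes\bigotimes_p I(\chi_p).
\]
\begin{enumerate}
\item There is a nonzero $G(\A)$-map $\phi\mapsto\varphi_\phi$ from $\Pi$ to the space of cusp forms on $G$.
\item If $q(\xi)=0$, the $\psi_\xi$-Fourier coefficient of $\varphi_\phi$ is zero. Otherwise, for $\phi=\otimes\phi_v$,
\[
\int_{N(\Q)\backslash N(\A)}\varphi_\phi(n)\psi_\xi(n)^{-1}dn=C(q(\xi))\prod_v\cW^*_{\xi,v}(\phi_v).
\]
Here the $\cW^*_{\xi,v}$ are normalized Jacquet integrals, and the numbers $C(D)$ are the normalized Fourier coefficients of a representation of weight $k+1/2$ attached to $\tau$ (see Subsection \ref{Coeffs}).
\end{enumerate}
\end{theorem}

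In level one this gives the following.

\begin{theorem}\label{LevelOne}
Let $f$ be a cuspidal Hecke eigenform for $\SL_2(\Z)$ of weight $2k\geq 30$, with $k$ odd. There is a nonzero cuspidal quaternionic modular form $\varphi$ on $G$ of weight $k+13$ and level one, which is a Hecke eigenform with the Satake parameters prescribed by \eqref{Arthur}. Its $L$-function of degree $248$ is
\[
L(s,\tau,\mathrm{Sym}^2)\prod_{n\in\{10,18,28\}}\prod_{j=1}^{n}L\big(s+\tfrac{n+1}{2}-j,\tau\big)
\prod_{n\in\{3,11,15,19,23,27,35\}}\prod_{j=1}^{n}\zeta\big(s+\tfrac{n+1}{2}-j\big),
\]
where $\tau$ is generated by $f$. In particular, $\varphi$ is nontempered at every prime.
\end{theorem}

The first lifting of this kind to groups of large rank is due to Ikeda \cite{I01}, for symplectic groups. It was extended to Hermitian and quaternionic unitary groups \cite{I08,Y10}, and by Kim and Yamauchi to the Hermitian form of $E_7$ \cite{KY16}. Ikeda and Yamana \cite{IY20} recast the construction in terms of Jacquet integrals, and we follow their point of view. All of these groups act on tube domains, so a cusp form is the sum of its Fourier coefficients along an abelian group. This fails for $G$, where $N$ is a Heisenberg group.

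For $G_2$, the analogous lifting was constructed by Gan and Gurevich \cite{GG06} by theta correspondence, and its Fourier expansion was studied by Kim and Yamauchi \cite{KY24}. Shan \cite{S25} used a theta correspondence to lift level one forms to the compact form of $F_4$. On $G$ itself, Pollack developed the Fourier expansion of quaternionic modular forms \cite{P20}, studied the noncuspidal forms of weights $4$ and $8$ \cite{P22}, and characterized cusp forms by symmetries of their Fourier and Fourier-Jacobi coefficients \cite{P24}. We know of no earlier construction of cusp forms on $E_8$ with parameter \eqref{Arthur}. We do not treat weights below $30$ or discrete series components at finite places, and we do not prove that the lift occurs with multiplicity one.

Our method comes from the work of Karasiewicz and Savin \cite{KS23} on the $p$-adic dual pair $\mathrm{Aut}(C)\times F_4$. They apply Weissman's Fourier-Jacobi functor \cite{W03} to turn a question about an exceptional group into one about a classical group and a Weil representation. They then compare the functor with the Fourier coefficients along $N$ by using the centers of two different Heisenberg subgroups. We use both steps globally. A Fourier-Jacobi functor sends $I(\chi)$ to a principal series of $\Mp$, and so transfers the automorphy of a form of half-integral weight to our Fourier series. The two centers then determine the nonabelian part of the series. A third center shows that the result is invariant under $G(\Q)$.

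The paper is organized as follows. Section \ref{Notation} fixes notation and states the results we quote. Section \ref{Jacquet} defines and bounds the $p$-adic Jacquet integrals. Section \ref{FJsec} computes the Fourier-Jacobi functor, and Section \ref{Real} applies it at the real place. Section \ref{Converse} proves the converse theorem. It is in the spirit of \cite{P24}, but it applies to arbitrary functions and is proved independently. Theorems \ref{Main} and \ref{LevelOne} are proved in Section \ref{Lift}.

\section{Notation}\label{Notation}

\subsection{Conventions}
Let $\psi$ be the character of $\Q\backslash\A$ with $\psi_\infty(x)=e^{2\pi ix}$. Representations of real groups are smooth Fr\'echet representations of moderate growth, and their tensor products are completed. We write $\cS(X)$ for the Schwartz space of a vector space $X$.

Let $S_0$ be a finite set of places containing $\infty$, $2$ and $3$. We enlarge it finitely many times. In particular, we assume that the groups and maps introduced below are defined over $\Z_p$ for $p\notin S_0$, that $G$ is reductive over these rings, and that Haar measures on unipotent groups give volume $1$ to the $\Z_p$-points.

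\subsection{The group $E_8$}
Let $J$ be the Jordan algebra of $3\times3$ Hermitian matrices over the octonion division algebra. It has a cubic norm $N_J$, a trace pairing $(x,y)$, an adjoint $x^\#$, and a cross product $x\times y=(x+y)^\#-x^\#-y^\#$. The trilinear form $(x\times y,z)$ is symmetric.

Let $G$ be the group built from $J$ as in \cite[Section 2.4]{KS23}. A split torus of rank $2$ grades its Lie algebra by a root system of type $G_2$, with simple roots $\alpha$ (long) and $\beta$ (short). The root group $U_\gamma=\{x_\gamma(\cdot)\}$ is isomorphic to $\mathbb G_a$ if $\gamma$ is long and to $J$ if $\gamma$ is short. Put
\[
\theta=2\alpha+3\beta,\qquad \theta'=\alpha+3\beta,\qquad Z=U_\theta,\qquad Z'=U_{\theta'},\qquad V=U_{\alpha+2\beta}Z'Z .
\]
The group $V$ is abelian. We use two maximal parabolic subgroups, $P=MN$ and $Q=LU$, where
\[
N=U_\alpha U_{\alpha+\beta}V,\qquad U=U_\beta U_{\alpha+\beta}V .
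\]
The group $P$ is the normalizer of $Z$. It acts on $Z$ by a character $\nu$, and its modular character is $|\nu|^{29}$. The kernel $M^1$ of $\nu$ on $M$ is simply connected of type $E_7$.

We write $\SL_2$ for the subgroup of $L$ generated by $U_{\pm\alpha}$, with $U_\alpha$ upper triangular, $m(t)=\mathrm{diag}(t,t^{-1})$, and standard Weyl element $s_\alpha$. It centralizes $U_{\alpha+2\beta}$ and acts on $ZZ'$ by the standard representation. Choose $s_\beta\in M^1(\Q)$ representing the reflection in $\beta$, and put
\[
w'=s_\alpha s_\beta s_\alpha s_\beta,\qquad w=w's_\alpha .
\]
Then $w$ represents the reflection in $\theta$.

We also view $\alpha,\theta,\theta'$ as roots of $E_8$, with inner product normalized so that roots have square length $2$. In Bourbaki's labeling, $\alpha=\alpha_8$, and $\theta$ is the highest root. The group $Q$ corresponds to $\alpha_7$. The root groups of $\pm\alpha_7$ are defined over $\Q$; they are given by a diagonal idempotent in $J\cong U_{\pm\beta}$.

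\subsection{Characters of $N$}
We identify the dual of $N/Z$ with $W=\Q\oplus J\oplus J\oplus\Q$. The coordinates of $\xi=(a,b,c,d)$ are dual to $U_{\theta'}$, $U_{\alpha+2\beta}$, $U_{\alpha+\beta}$, $U_\alpha$, in this order. Let $\psi_\xi$ be the corresponding character of $N$. The group $M$ acts on $W$ by $\psi_{m\xi}(mnm^{-1})=\psi_\xi(n)$. For a suitable parametrization of the root groups,
\begin{equation}\label{nx}
x_\beta(x)\xi=\big(a,\ b+ax,\ c+b\times x+ax^\#,\ d+(c,x)+(b,x^\#)+aN_J(x)\big),
\end{equation}
and $x_{-\beta}(x)$ acts by the same formula with the order of the coordinates reversed \cite[Section 2.5]{KS23}. The quartic form
\[
q(\xi)=(ad-(b,c))^2+4aN_J(c)+4dN_J(b)-4(b^\#,c^\#)
\]
satisfies $q(m\xi)=\nu(m)^{-2}q(\xi)$. Over $\overline\Q$, the group $M^1$ is transitive on each fiber $q=D\neq0$, with connected stabilizer \cite{H71}.

In coordinates dual to root vectors, each monomial of $q(\xi)$ involves four roots with sum $2\theta$. Each monomial of $N_J(b)$ involves three roots with sum $\theta+\theta'$. In particular, $\alpha_7^\vee(t)\in M\cap L$ multiplies $N_J(b)$ by $t^{-1}$.

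\subsection{Degenerate principal series on $E_8$}
For a character $\chi$ of $\Q_v^\times$, let $I(\chi)$ be the space of smooth functions on $G(\Q_v)$ such that
\[
\phi(mng)=\chi(\nu(m))|\nu(m)|^{29/2}\phi(g).
\]
If $p\notin S_0$ and $\chi$ is unramified, $\phi^0$ denotes the $G(\Z_p)$-fixed vector with $\phi^0(1)=1$.

Let $K_\infty=(\mathrm{SU}_2\times E_7)/\mu_2$ be a maximal compact subgroup of $G(\R)$. Let $V_\ell$ be the representation $\mathrm{Sym}^{2\ell}$ of $\mathrm{SU}_2$, and let $\mathcal D_\ell$ be the Schmid operator on $K_\infty$-equivariant functions $G(\R)\to V_\ell$. A quaternionic modular form of weight $\ell$ is a $K_\infty$-equivariant $V_\ell$-valued automorphic form killed by $\mathcal D_\ell$. For $\xi\in W(\R)$ put
\[
p_\xi(T)=aN_J(T)+(b,T^\#)+(c,T)+d,
\]
where $T$ lies in the tube domain $\mathcal H=\{X+iY\mid X,Y\in J(\R),\ Y>0\}$.

\begin{proposition}[Pollack {\cite[Section 1.2]{P20}}; see also Wallach \cite{Wa03}]\label{Pollack}
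Let $\ell\geq 28$ and $\chi_\infty=\sgn^\ell|\cdot|^{\ell-27/2}$.
\begin{enumerate}
\item There is a nonzero $K_\infty$-equivariant function $\phi_\ell:G(\R)\to V_\ell$, killed by $\mathcal D_\ell$, whose coordinates lie in $I(\chi_\infty)$.
\item Let $\xi\neq0$ and suppose that $p_\xi$ has a zero in $\mathcal H$. Then every $K_\infty$-equivariant function $\Phi:G(\R)\to V_\ell$ of moderate growth that is killed by $\mathcal D_\ell$ and satisfies $\Phi(ng)=\psi_\xi(n)\Phi(g)$ is zero.
\end{enumerate}
\end{proposition}

The function $\phi_\ell$ is the solution $\nu^\ell|\nu|\,x^\ell y^\ell$ in Pollack's description of constant terms. We let $\Pi_\ell$ be the closed subrepresentation of $I(\chi_\infty)$ generated by its coordinates. The condition $\ell\geq28$ is the range of the quaternionic discrete series of Gross and Wallach \cite{GW96}.

\subsection{The metaplectic group}\label{Meta}
Let $\Mp$ be the two-fold cover of $\SL_2$. Let $(X,\mathsf q)$ be a quadratic space of odd dimension $n$ over $\Q_v$. The Weil representation on $\cS(X)$ satisfies
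\[
\omega(x_\alpha(z))f(x)=\psi(z\mathsf q(x))f(x),\qquad \omega(\tilde m)f(x)=\mu_X(\tilde m)|t|^{n/2}f(tx),
\]
where $\tilde m$ lies over $m(t)$. The element $s_\alpha$ acts by a multiple of the Fourier transform. The genuine character $\mu_X$ depends only on the signed discriminant $(-1)^{(n-1)/2}\det X$. Write $\mu$ for the character attached to discriminant $1$; then discriminant $-1$ gives $\mu^{-1}$. Globally, $\prod_v\mu_v$ is trivial on the rational torus, and $\Theta(f)=\sum_{x\in X(\Q)}f(x)$ is $\SL_2(\Q)$-invariant.

Let $\tI(\chi)$ be the space of smooth functions on $\Mp$ with
\[
h(x_\alpha(z)\tilde mg)=\mu(\tilde m)\chi(t)|t|\,h(g).
\]
For $d\neq0$ it has the Whittaker functional $\cW_d(h)=\int h(s_\alpha x_\alpha(z))\psi(-dz)dz$, defined as a stable integral at finite places. Let $p\notin S_0$, let $\chi$ be unramified, and let $h^0$ be the normalized spherical vector. Then
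\begin{equation}\label{CS}
\cW_d(h^0)=\begin{cases}1+\big(\frac dp\big)\chi(p)p^{-1/2}&\text{if }\ord_pd=0,\\ 1-\chi(p)^2p^{-1}&\text{if }\ord_pd=1.\end{cases}
\end{equation}

At the real place, $\tI(\sgn^\epsilon|\cdot|^{k-1/2})$ has exactly one proper nonzero closed subrepresentation. It is a discrete series of extreme weight $\pm(k+1/2)$. Each of these two discrete series has Whittaker functionals, unique up to a scalar, for $d$ of one sign only. Let $\sigma_\infty$ be the one for which the sign is negative.

\begin{proposition}[Waldspurger \cite{Wal91}]\label{Wald}
Let $\tau$ be as in Theorem \ref{Main}. Then $\sigma=\sigma_\infty\otimes\bigotimes_p\tI(\chi_p)$ is an irreducible cuspidal automorphic representation of $\Mp(\A)$.
\end{proposition}

Indeed, the $\chi_p$ are unitary by Deligne's theorem, and $\tI(\chi_p)$ is the only member of the local packet of $\tau_p$. The representation $\sigma_\infty$ is the member of the packet of $\tau_\infty$ that is not $\psi$-generic, so its sign is $-1$. Waldspurger's condition for automorphy is that the product of the local signs equals $\epsilon(1/2,\tau)$.

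\section{Jacquet Modules}\label{Jacquet}

In this section we work over $\Q_p$, where $G$ is split. Our objective is to define the Jacquet integrals on $I(\chi)$ and to bound them uniformly in $p$. For $b\in J$, write $\psi_b=\psi_{(0,b,0,0)}$.

\begin{lemma}\label{Open}
Let $\chi$ be any character.
\begin{enumerate}
\item If $q(\xi)\neq0$, then $I(\chi)$ has the same $(N,\psi_\xi)$-coinvariants as its subspace of functions supported in the open set $PwN$.
\item If $N_J(b)\neq0$, then $I(\chi)$ has the same $(V,\psi_b)$-coinvariants as its subspace of functions supported in the open set $Pw'Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Section 6]{BZ76}, it suffices to show that the character is nontrivial on the stabilizer of each point of $P\backslash G$ outside the open set. Identify $P\backslash G$ with the set of conjugates of the root line of $\theta$. Conjugation by $P$ preserves the hypothesis in (1), and conjugation by $Q$ preserves the hypothesis in (2). So, by the Bruhat decomposition, we may assume that the point is the line of a root $\gamma$ of $E_8$.

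Its stabilizer contains the root groups of all $\delta$ with $\langle\delta,\gamma\rangle\geq0$. If the character is trivial on the stabilizer, then $\xi$, respectively $b$, is supported on roots $\delta$ with $\langle\delta,\gamma\rangle\leq-1$. In case (1), four such roots add up to $2\theta$. Hence $\langle\theta,\gamma\rangle\leq-2$ and $\gamma=-\theta$. In case (2), three such roots add up to $\theta+\theta'$. Hence $\langle\theta+\theta',\gamma\rangle\leq-3$, and $\gamma$ is $-\theta$ or $-\theta'$. In both cases the point is in the open set.
\end{proof}

Let $q(\xi)\neq0$. By the lemma, the integral
\begin{equation}\label{Jint}
\cW_\xi(\phi)=\int_N\phi(wn)\psi_\xi(n)^{-1}dn,
\end{equation}
defined for $\phi$ supported in $PwN$, extends uniquely to an $(N,\psi_\xi)$-equivariant functional on $I(\chi)$. It is nonzero.

Suppose that $|\chi|=|\cdot|^s$ with $s>27/2$. Then \eqref{Jint} converges absolutely for all $\phi$, by the Gindikin-Karpelevich formula, because the roots of $N/Z$ have height at most $28$. This also holds over $\R$, where we take \eqref{Jint} as the definition of $\cW_\xi$. In all cases a change of variables gives
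\begin{equation}\label{Mlaw}
\cW_{m\xi}(m\phi)=\chi(\nu(m))^{-1}|\nu(m)|^{29/2}\,\cW_\xi(\phi),\qquad m\in M.
\end{equation}

\begin{lemma}\label{Bound}
\begin{enumerate}
\item If $p\notin S_0$ and $\chi=|\cdot|^s$, then $\cW_\xi(\phi^0)$ is holomorphic for $\mathrm{Re}(s)>-1$.
\item There is a constant $A$, independent of $p$, with the following property. Let $\chi$ be unitary, let $\phi\in I(\chi)$, and let $\mathcal L\subset W(\Q_p)$ be a lattice. Then there is $B$ such that
\[
|\cW_\xi(\phi)|\leq B\,|q(\xi)|_p^{-A}\qquad(\xi\in\mathcal L,\ q(\xi)\neq0).
\]
If $p\notin S_0$, $\phi=\phi^0$ and $\mathcal L=W(\Z_p)$, we can take $B=p^A$.
\end{enumerate}
\end{lemma}

\begin{proof}
We adapt the stabilization argument of Casselman and Shalika \cite{CS80}. Suppose first that $p\notin S_0$, $\chi=|\cdot|^s$, $\phi=\phi^0$ and $\xi\in W(\Z_p)$. For $X\in\mathrm{Lie}(N/Z)$ put
\[
\phi_Z(X)=\int_Z\phi(w\exp(X)z)\,dz .
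\]
We have $|\phi^0(g)|=\|\Ad(g^{-1})e_\theta\|^{-\mathrm{Re}(s)-29/2}$, where $e_\theta$ is a root vector. For $g=w\exp(X)x_\theta(z)$, the component of $\Ad(g^{-1})e_\theta$ along $e_{-\theta}$ is a unit. Its component in $\mathrm{Lie}(M)$ has the form $y(X)+zH$, where $H$ is a unit multiple of the coroot of $\theta$. Hence $\phi_Z$ converges for $\mathrm{Re}(s)>-1$, it is holomorphic in $s$, and $|\phi_Z|\leq2$. It is invariant under $M(\Z_p)$.

The map $\mathrm{Lie}(M)\to W$, $Y\mapsto Y\xi$, is surjective when $q(\xi)\neq0$. By the Nullstellensatz, a power $q^e$, with $e\geq1$, lies in the ideal generated by its maximal minors. After enlarging $S_0$, Cramer's rule gives
\[
\mathrm{Lie}(M)(\Z_p)\,\xi\supset q(\xi)^eW(\Z_p).
\]
Let $\|X\|=p^t$ with $t\geq2+2e\,\ord_pq(\xi)$, and put $j=\lceil t/2\rceil$. For $Y\in\mathrm{Lie}(M)(\Z_p)$,
\[
\psi_\xi(\exp(p^jY)X)=\psi_\xi(X)\,\psi_\xi(p^jYX).
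\]
The last factor is a nontrivial character of $Y$, since $t-j>e\,\ord_pq(\xi)$. Averaging over $Y$ shows that the integral of $\phi_Z\psi_\xi^{-1}$ over $\|X\|=p^t$ is zero.

The same argument applies to any $p$, $\phi$ and $\mathcal L$. The bound on $\phi_Z$ and the thresholds for $t$ and $j$ change by constants, and $e$ does not change. So the integral of $\phi_Z\psi_\xi^{-1}$ over $\|X\|\leq p^t$ is independent of $t$ for large $t$. It defines an equivariant functional extending \eqref{Jint}, which must be $\cW_\xi$. This proves (1). In the unramified case we may take $t=1+2e\,\ord_pq(\xi)$, so that $|\cW_\xi(\phi^0)|\leq2p^{56t}$, and (2) follows in the same way in general.
\end{proof}

\section{The Fourier-Jacobi functor}\label{FJsec}

In this section we relate $I(\chi)$ to the principal series $\tI(\chi)$ of $\Mp$. The main result is Proposition \ref{FJ}. We work over any $\Q_v$. If $v=\infty$ we assume that $|\chi|=|\cdot|^s$ with $s>27/2$.

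Fix $b\in J(\Q_v)$ with $N_J(b)=1/4$, so that $q(0,b,0,d)=d$.

\subsection{The Weil representation}
Consider the quadratic form $\mathsf q_b(y)=(b,y^\#)$ on $J$. Its determinant is a polynomial of degree $27$ in $b$, semi-invariant under the similitude group of $N_J$. So it is a constant multiple of $N_J(b)^9$.

The form $\mathsf q_1$ is the sum of
\[
y_1y_2+y_2y_3+y_3y_1=(y_1+y_3)(y_2+y_3)-y_3^2
\]
and three copies of the negative of the octonion norm. Its signed discriminant is $-1$. Hence $\mathsf q_b$ is nondegenerate, with signed discriminant $-1$. More generally, $y\mapsto b\times y$ is bijective whenever $N_J(b)\neq0$.

The character $\psi_b$ of $V$ is fixed by $\SL_2\ltimes U$. By \eqref{nx}, the commutator pairing of $U_\beta$ and $U_{\alpha+\beta}$ is given by $(b\times y,X)$, so $U$ has a Heisenberg quotient polarized by these two groups. Let $\omega_b$ be the representation of $U$ induced from the character $\psi_b$ of $U_{\alpha+\beta}V$. We realize it on $\cS(J)$ by restricting functions to $U_\beta$, and write $\ev_y$ for evaluation at $y$.

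The representation $\omega_b$ extends to $\Mp\ltimes U$. By \eqref{nx}, $x_\alpha(z)$ acts by multiplication by $\psi(z\mathsf q_b(y))$. Thus $\Mp$ acts by the Weil representation of $(J,\mathsf q_b)$, and the associated genuine character is $\mu^{-1}$.

\subsection{The Fourier-Jacobi map}
At a finite place, the Fourier-Jacobi functor sends a representation $\pi$ of $G$ to $\mathrm{Hom}_U(\omega_b,\pi_{V,\psi_b})$. We need its value on $I(\chi)$ in the following form, which also makes sense over $\R$.

\begin{proposition}\label{FJ}
There are an $\SL_2\ltimes U$-map $\FJ_b:I(\chi)\to\tI(\chi)\otimes\omega_b$, continuous if $v=\infty$, and a constant $\gamma_{b,v}\neq0$ such that
\begin{equation}\label{FJid}
\cW_{(0,b,0,d)}=\gamma_{b,v}\,(\cW_d\otimes\ev_0)\circ\FJ_b\qquad\text{for all }d\neq0.
\end{equation}
\end{proposition}

\begin{proof}
For $j\in\SL_2\ltimes U$ put
\[
F_\phi(j)=\int_V\phi(w'nj)\psi_b(n)^{-1}dn .
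\]
If $v$ is finite, we first take $\phi$ supported in $Pw'Q$, and extend $\phi\mapsto F_\phi$ to $I(\chi)$ by Lemma \ref{Open}. If $|\chi|=|\cdot|^s$ with $s>27/2$, at any place, then $F_\phi$ is given by the integral for all $\phi$. In that range the integral of $|\phi(w'nj)|$ over $n\in VU_\beta$ converges, since it is the intertwining integral for $w'$.

We have $w'^{-1}\theta=-\theta'$. So $w'^{-1}Pw'$ meets $\SL_2\ltimes U$ in the group generated by $m(t)$, $U_\alpha$ and $U_{\alpha+\beta}$, and $\nu(w'm(t)w'^{-1})=t$. It follows that
\begin{equation}\label{Fequi}
F_\phi(nj)=\psi_b(n)F_\phi(j)\quad(n\in N),\qquad F_\phi(m(t)j)=\chi(t)|t|^{29/2}F_\phi(j).
\end{equation}

For $g\in\SL_2$ put $f_g(y)=F_\phi(x_\beta(y)g)$. We claim that $f_g\in\cS(J)$. If $v$ is finite, this follows from the support of $\phi$. Let $v=\infty$, and replace $\phi$ by $g\phi$ so that $g=1$. Differentiating $\phi$ along $U_\beta$ differentiates $f_1$. By \eqref{Fequi}, differentiating $\phi$ along $X\in\mathrm{Lie}(U_{\alpha+\beta})$ multiplies $f_1$ by a nonzero constant times $(b\times y,X)$. Since $f_1$ is integrable for every $\phi$, it is a Schwartz function, and it depends continuously on $\phi$.

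For $g\in\Mp$ define $\mathbf h(g)=\omega_b(g)^{-1}f_g$. By \eqref{nx} and \eqref{Fequi},
\[
f_{x_\alpha(z)g}(y)=\psi(z\mathsf q_b(y))f_g(y),\qquad f_{m(t)g}(y)=\chi(t)|t|^{29/2}f_g(ty).
\]
Comparing with the formulas for $\omega_b$, where $\dim J=27$, gives
\[
\mathbf h(x_\alpha(z)\tilde mg)=\mu(\tilde m)\chi(t)|t|\,\mathbf h(g).
\]
So $\mathbf h\in\tI(\chi)\otimes\cS(J)$, and we put $\FJ_b(\phi)=\mathbf h$. The identity
\[
F_\phi(ng)=\ev_0\big(\omega_b(ng)\mathbf h(g)\big),\qquad n\in U,\ g\in \Mp,
\]
shows that $\FJ_b$ is equivariant.

Both sides of \eqref{FJid} are $(N,\psi_{(0,b,0,d)})$-equivariant. So at a finite place we may assume that $\phi$ is supported in $PwN$. Then, at every place, the following integrals converge absolutely. We have $w=w's_\alpha$, and $s_\alpha$ conjugates $VU_{\alpha+\beta}$ to $VU_\beta$ and fixes $\psi_b$ on $V$. Hence, up to a constant coming from the measures,
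\[
\cW_{(0,b,0,d)}(\phi)=\int\psi(-dz)\int_J\Big(\omega_b(s_\alpha x_\alpha(z))\,\mathbf h(s_\alpha x_\alpha(z))\Big)(y)\,dy\,dz .
\]
By Fourier inversion, the inner integral is a nonzero constant times $\ev_0(\mathbf h(s_\alpha x_\alpha(z)))$. This proves \eqref{FJid}.
\end{proof}

\subsection{Unramified calculation}
Let $p\notin S_0$, and let $\chi$ be unramified and unitary. Let $f^0$ be the characteristic function of $J(\Z_p)$. Put
\[
\kappa_p=(1-\chi(p)p^{-11/2})(1-\chi(p)p^{-19/2})(1-\chi(p)p^{-29/2})\neq0 .
\]

\begin{proposition}\label{Unr}
\begin{enumerate}
\item If $b\in J(\Z_p)$ and $N_J(b)=1/4$, then $\gamma_{b,p}=1$ and $\FJ_b(\phi^0)=\kappa_p\,h^0\otimes f^0$.
\item If $\xi\in W(\Z_p)$ and $q(\xi)$ is a unit, then $\cW_\xi(\phi^0)=\kappa_p\cW_{q(\xi)}(h^0)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The form $\mathsf q_b$ is unimodular. So $f^0$ spans the $U(\Z_p)$-fixed vectors in $\omega_b$, and it is fixed by $\SL_2(\Z_p)$. It follows that $\gamma_{b,p}=1$ and that $\FJ_b(\phi^0)=F_{\phi^0}(1)\,h^0\otimes f^0$, for every unramified $\chi$.

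We first compute $F_{\phi^0}(1)$ for $\chi=|\cdot|^{u-29/2}$ with $\mathrm{Re}(u)$ large. The element $s_\alpha s_\beta$ sends the roots $\theta$, $\alpha+2\beta$, $\theta'$ to $\theta'$, $\beta$, $-\alpha$. Also $s_\beta$ sends $\theta'$ to $\alpha$. Hence
\[
F_{\phi^0}(1)=\int\Psi(x_{-\alpha}(z))\,dz,
\]
where
\[
\Psi(g)=\int_J\phi_1(s_\beta x_\beta(X)g)\psi(-(b',X))\,dX,\qquad \phi_1(g)=\int\phi^0(s_\alpha x_\alpha(z)g)\,dz .
\]
Here $b'\in J(\Z_p)$ is the image of $b$ under $s_\alpha s_\beta$, and it has unit norm.

The function $\Psi$ is right $G(\Z_p)$-invariant and left $N$-invariant. On the left it transforms under $U_\beta$ by the character given by $b'$. For $|z|>1$ we have $x_{-\alpha}(z)\in U_\alpha m(z^{-1})G(\Z_p)$. For $X\in J(\Z_p)$,
\[
\Psi(m(z^{-1}))=\Psi(m(z^{-1})x_\beta(X))=\psi((b',zX))\,\Psi(m(z^{-1})),
\]
so $\Psi(m(z^{-1}))=0$. Thus $F_{\phi^0}(1)=\Psi(1)$.

Now $\phi_1(1)=(1-p^{-u})/(1-p^{1-u})$. The restriction of $\phi_1$ to $M^1$ is a spherical vector induced from the parabolic subgroup with radical $U_\beta$, and it transforms under $\alpha_7^\vee(t)$ by $|t|^{u-1}$. So $\Psi(1)/\phi_1(1)$ is the Siegel series of $J$ with parameter $u-1$. Karel \cite{K74} (see also \cite{KY16}) showed that the Siegel series with parameter $r$, at an integral element of unit norm, is
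\[
(1-p^{-r})(1-p^{4-r})(1-p^{8-r}).
\]
Therefore
\[
F_{\phi^0}(1)=(1-p^{-u})(1-p^{5-u})(1-p^{9-u})=\kappa_p .
\]

By \eqref{FJid} we get $\cW_{(0,b,0,d)}(\phi^0)=\kappa_p\cW_d(h^0)$ for units $d$ and $\mathrm{Re}(u)$ large. By Lemma \ref{Bound} and \eqref{CS}, this identity extends to unitary $\chi$. There $\cW_d(h^0)\neq0$, so \eqref{FJid} forces $F_{\phi^0}(1)=\kappa_p$. This proves (1).

The map $(m,\xi)\mapsto(m\xi,\xi)$, from $M^1\times\{q\neq0\}$ to the variety of pairs with the same nonzero value of $q$, is smooth and surjective with geometrically connected fibers. After enlarging $S_0$, this remains true over $\Z_p$. By the theorem of Lang and Hensel's lemma, $\xi$ is $M^1(\Z_p)$-conjugate to $(0,b,0,q(\xi))$ with $b=\mathrm{diag}(1,1,1/4)$. So (2) follows from (1) and \eqref{Mlaw}.
\end{proof}

\section{The real place}\label{Real}

Let $k\geq15$, $\ell=k+13$, and $\chi_\infty=\sgn^\ell|\cdot|^{k-1/2}$. Since $k-1/2>27/2$, the results of Section \ref{FJsec} apply. We show that $\FJ_b$ carries $\Pi_\ell$ into $\sigma_\infty\otimes\omega_b$.

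\begin{lemma}\label{Vanish}
Let $\xi\in W(\R)$ with $q(\xi)\neq0$. Then $\cW_\xi$ vanishes on $\Pi_\ell$ in the following cases:
\begin{enumerate}
\item $\xi=(0,b,c,d)$ with $N_J(b)=0$;
\item $\xi=(0,b,0,d)$ with $N_J(b)=1/4$ and $d>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We apply Proposition \ref{Pollack} to the function $g\mapsto\cW_\xi(g\phi_\ell)$. Since $\cW_\xi$ is continuous, it suffices to find a zero of $p_\xi$ in $\mathcal H$.

(1) If $c\in b\times J$, then $\xi$ is conjugate to some $(0,b,0,d')$ by \eqref{nx}, and $q(\xi)=0$. So $c\notin b\times J$. The map $x\mapsto b\times x$ is self-adjoint, so there is a real $x$ with $b\times x=0$ and $(c,x)\neq0$. Then $p_\xi(T+tx)=p_\xi(T)+t(c,x)$ for $t\in\R$.

Also $b\neq0$, since $q(\xi)\neq0$, and so $b\times1\neq0$. The imaginary part of $p_\xi(X+i\cdot 1)$ is $(b\times1,X)+(c,1)$, which vanishes for a suitable real $X$. Adding a multiple of $x$ to $X$ makes the real part vanish as well.

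(2) After an automorphism of $J(\R)$, we have $b=\mathrm{diag}(b_1,b_2,b_3)$ with $b_1>0$. Then
\[
p_\xi(\mathrm{diag}(i,iy,iy))=d-(b_2+b_3)y-b_1y^2,
\]
which has a root $y>0$.
\end{proof}

\begin{lemma}\label{Nonvanish}
There is $b\in J(\Q)$ with $N_J(b)=1/4$ such that $\cW_{(0,b,0,d)}$ is nonzero on $\Pi_\ell$ for all $d<0$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the set of real $\xi$ with $q(\xi)\neq0$ such that $\cW_\xi$ is nonzero on $\Pi_\ell$. It is open and $M(\R)$-stable.

Suppose that $\Omega$ is empty. As a function of $\xi$, $\cW_\xi(\phi)$ is the Fourier transform of the continuous integrable function $\phi_Z$ on $N/Z$. So $\int_Z\phi(wz)dz=0$ for all $\phi\in\Pi_\ell$.

Restrict $\phi$ to the group $\SL_2(\R)$ generated by $U_{\pm\theta}$. It lies in the principal series induced, without normalization, from $|t|^{2\ell+2}$. We may choose $K_\infty$ to contain the rotation subgroup of this $\SL_2(\R)$. The weights of the rotation subgroup on the Lie algebra of $G$ are at most $2$ in absolute value. So its weights $r$ on $V_\ell$ satisfy $|r|\leq2\ell$.

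Choose a vector $\phi$ of weight $r$ in the span of the coordinates of $\phi_\ell$, with $\phi(1)\neq0$. Then $r$ is even, and $\int_Z\phi(wz)dz$ is a nonzero multiple of
\[
\int_\R(z+i)^{-\ell-1-r/2}(z-i)^{-\ell-1+r/2}dz .
\]
Both exponents are negative integers, so this is nonzero by the residue theorem. Hence $\Omega$ is nonempty.

Choose $\xi\in\Omega$ with $d\neq0$. The first coordinate of $x_{-\beta}(t\cdot1)\xi$ is a real cubic polynomial in $t$, so we may arrange that $a=0$. By Lemma \ref{Vanish}, $N_J(b)\neq0$, so we may arrange that $c=0$. Since $\Omega$ is open, we may take $b$ rational. Applying $\alpha_7^\vee(t)$ with $t$ rational, we get $N_J(b)=1/4$. Then $d<0$ by Lemma \ref{Vanish}. Finally, $m(t)$ fixes $b$ and multiplies $d$ by $t^{-2}$.
\end{proof}

\begin{proposition}\label{RealFJ}
The proper nonzero closed subrepresentation of $\tI(\chi_\infty)$ is $\sigma_\infty$, and $\cW_d$ is nonzero on it for $d<0$. For every real $b$ with $N_J(b)=1/4$,
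\[
\FJ_b(\Pi_\ell)\subset\sigma_\infty\otimes\omega_b .
\]
\end{proposition}

\begin{proof}
Let $\sigma'$ be the set of $h\in\tI(\chi_\infty)$ with $\cW_d(gh)=0$ for all $g\in\Mp(\R)$ and all $d>0$. It is a proper closed subrepresentation.

Let $\mathbf h\in\FJ_b(\Pi_\ell)$ and $d>0$. By Lemma \ref{Vanish} and \eqref{FJid}, the functional $\cW_d\otimes\ev_0$ kills $x_\beta(y)g\mathbf h$ for all $y$ and $g$. Thus $\cW_d\otimes\ev_y$ kills $g\mathbf h$ for all $y$, and so $(\cW_d\circ g)\otimes\mathrm{id}$ kills $\mathbf h$. Hence $\mathbf h\in\sigma'\otimes\omega_b$.

By Lemma \ref{Nonvanish} and \eqref{FJid}, $\cW_d$ is nonzero on $\sigma'$ for $d<0$. So $\sigma'=\sigma_\infty$, by the facts recalled in Subsection \ref{Meta}.
\end{proof}

\section{A converse theorem}\label{Converse}

In this section we give a criterion for a function to be the constant term along $Z$ of a function on $G(\Q)\backslash G(\A)$. Let $\Phi$ be a continuous function on $G(\A)$ that is left invariant under $P(\Q)Z(\A)$. For $a\in\Q$ put
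\[
\Phi_a(g)=\int_{\Q\backslash\A}\Phi(x_{\theta'}(z)g)\psi(-az)\,dz .
\]

\begin{theorem}\label{Conv}
Assume that $\Phi_0$ is left $\SL_2(\Q)$-invariant, and that the series
\begin{equation}\label{Series}
\varphi(g)=\Phi_0(g)+\sum_{\gamma\in U_\alpha(\Q)\backslash\SL_2(\Q)}\Phi_1(\gamma g)
\end{equation}
converges absolutely and locally uniformly. Then $\varphi$ is left $G(\Q)$-invariant, and its constant term along $Z$ is $\Phi$.
\end{theorem}

\begin{proof}
First we treat $Q(\Q)$. The function $\Phi_1$ transforms under $ZZ'$ by a character given by a rational linear form $\eta_0$ with kernel $Z$. The stabilizer $Q_1$ of $\eta_0$ in $Q$ normalizes $Z$, so it lies in $P$. Hence $\Phi_1$ is left $Q_1(\Q)$-invariant. Since $\SL_2(\Q)$ is transitive on the nonzero rational linear forms on $ZZ'$, we have
\[
U_\alpha(\Q)\backslash\SL_2(\Q)=Q_1(\Q)\backslash Q(\Q).
\]
The function $\Phi_0$ is invariant under $(P\cap Q)(\Q)$ and $\SL_2(\Q)$, which generate $Q(\Q)$. So $\varphi$ is left $Q(\Q)$-invariant.

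The series \eqref{Series} is the Fourier expansion of $\varphi$ along $ZZ'$. The terms that are trivial on $Z$ are $\Phi_0$ and $\Phi_1(m(t)g)=\Phi_{1/t}(g)$, for $t\in\Q^\times$. So the constant term of $\varphi$ along $Z$ is $\Phi$.

Let $\SL_2'\subset M$ be the subgroup attached to $\alpha_7$. Since $Q(\Q)$ is a maximal subgroup of $G(\Q)$, it remains to prove invariance under $\SL_2'(\Q)$.

The groups $\SL_2$ and $\SL_2'$ are the upper and lower $2\times2$ blocks in a subgroup $\SL_3$. The root groups of $\theta$, $\theta'$ and $\theta'-\alpha_7$ span an abelian subgroup of $U$. The group $\SL_3$ acts on it as on column vectors, with $Z$ as the first coordinate. Let $\varphi_\eta$ be the Fourier coefficients of $\varphi$ along this subgroup, indexed by row vectors $\eta=(\eta_1,\eta_2,\eta_3)\in\Q^3$. The function $\varphi$ is invariant under $\gamma\in\SL_3(\Q)$ if and only if
\begin{equation}\label{Good}
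\varphi_\eta(\gamma g)=\varphi_{\eta\gamma}(g)
\end{equation}
for all $\eta$. We know \eqref{Good} in two cases:
\begin{enumerate}
\item[(i)] $\gamma$ lies in $\SL_2(\Q)$ or is upper triangular, because then $\gamma\in Q(\Q)$;
\item[(ii)] $\gamma\in\SL_2'(\Q)$ and $\eta_1=0$, because then $\varphi_\eta$ is a Fourier coefficient of $\Phi$.
\end{enumerate}

Let $\gamma\in\SL_2'(\Q)$ and $\eta^0=(\eta_1,0,0)$. Let $s'$ be a Weyl element of $\SL_2'(\Q)$. Put $r=s's_\alpha$ and $\eta'=\eta^0r^{-1}=(0,0,\pm\eta_1)$. By (ii) and then (i),
\[
\varphi_{\eta'}(rg)=\varphi_{\eta's'}(s_\alpha g)=\varphi_{\eta^0}(g).
\]
The element $r\gamma r^{-1}$ lies in $\SL_2(\Q)$ and fixes $\eta'$. So (i) gives
\[
\varphi_{\eta^0}(\gamma g)=\varphi_{\eta'}(r\gamma r^{-1}\cdot rg)=\varphi_{\eta'}(rg)=\varphi_{\eta^0}(g).
\]

Finally, let $\eta_1\neq0$. Then $\eta=\eta^0n$, where $n$ is unipotent and differs from the identity only in the first row. The element $\gamma^{-1}n\gamma$ has the same shape. By (i) and the last display,
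\[
\varphi_\eta(\gamma g)=\varphi_{\eta^0}(n\gamma g)=\varphi_{\eta^0}(\gamma^{-1}n\gamma g)=\varphi_{\eta\gamma}(g).
\]
Together with (ii), this proves \eqref{Good} for all $\eta$.
\end{proof}

\section{Lifting from $\PGL_2$ to $E_8$}\label{Lift}

We now prove the main theorems. Let $\tau$ and $\Pi$ be as in Theorem \ref{Main}, and let $\sigma$ be as in Proposition \ref{Wald}. Put $\ell=k+13$ and $\chi_\infty=\sgn^\ell|\cdot|^{k-1/2}$. We assume that $S_0$ contains the primes where $\tau$ is ramified. By Proposition \ref{RealFJ}, we may view $\sigma$ as a subrepresentation of $\bigotimes_v\tI(\chi_v)$.

\subsection{The Fourier coefficients}\label{Coeffs}
For $D\in\Q^\times$, let $D_0$ be the squarefree integer in its square class. For $p\notin S_0$ put $\lambda_p(D)=\cW_{D_0,p}(h^0)$. By \eqref{CS}, $|\lambda_p(D)|\geq1-p^{-1/2}$. For $p\notin S_0$ define
\[
\cW^*_{D,p}=\frac{\cW_{D,p}}{\lambda_p(D)},\qquad
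\cW^*_{\xi,p}=\frac{\cW_{\xi,p}}{\kappa_p\lambda_p(q(\xi))},\qquad
\FJ^*_{b,p}=\frac{\FJ_{b,p}}{\kappa_p}.
\]
At the places in $S_0$, the starred maps are the original ones. By Proposition \ref{Unr},
\begin{equation}\label{One}
\cW^*_{\xi,p}(\phi^0)=1\qquad\text{if }p\notin S_0,\ \xi\in W(\Z_p)\text{ and }q(\xi)\in\Z_p^\times .
\end{equation}

For $h\in\sigma$ let $\mathcal F_D(h)=\int_{\Q\backslash\A}h(x_\alpha(z))\psi(-Dz)dz$. It is zero for $D>0$, and we put $C(D)=0$ in that case. For $D<0$, the uniqueness of Whittaker functionals lets us define $C(D)$ by
\[
\mathcal F_D=C(D)\prod_v\cW^*_{D,v}.
\]
Since $\sigma$ is cuspidal, some $C(D)$ is nonzero.

\begin{lemma}\label{CD}
For $t\in\Q^\times$ we have $C(t^{-2}D)=C(D)\prod_v\chi_v(t)$. On any lattice in $\Q$, $C(D)$ is bounded by a polynomial in $|D|$.
\end{lemma}

\begin{proof}
We have $\mathcal F_{t^{-2}D}(m(t)h)=\mathcal F_D(h)$. Locally, for $\tilde m$ over $m(t)$,
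\begin{equation}\label{Tlaw}
\cW_{t^{-2}D}(\tilde mh)=\mu(s_\alpha\tilde ms_\alpha^{-1})\chi(t)^{-1}|t|\,\cW_D(h).
\end{equation}
Taking the product over all places gives the first assertion.

Since the $\chi_p$ are unitary, the second assertion reduces to the case $D=D_0<0$. For $p\notin S_0$ take $h_p=h^0$. For finite $p\in S_0$, take $h_p$ supported in the open cell, with $h_p(s_\alpha x_\alpha(z))$ the characteristic function of $\Z_p$. Then $\cW^*_{D_0,p}(h_p)=1$ for all $p$. Fix $h_\infty\in\sigma_\infty$ with $\cW_{-1}(h_\infty)\neq0$, and translate it by $m(|D_0|^{-1/2})$. The cusp form $\otimes h_v$ is bounded, and translation does not change its supremum. So \eqref{Tlaw} bounds $C(D_0)$ by a constant times a power of $|D_0|$.
\end{proof}

For $\xi\in W(\Q)$ define a functional on $\Pi$ by
\[
\Lambda_\xi=C(q(\xi))\prod_v\cW^*_{\xi,v}\quad\text{if }q(\xi)\neq0,\qquad \Lambda_\xi=0\quad\text{if }q(\xi)=0 .
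\]
By \eqref{One}, the product is finite on each pure tensor. The functional $\Lambda_\xi$ is $(N(\A),\psi_\xi)$-equivariant. Recall that $q(m\xi)=\nu(m)^{-2}q(\xi)$ and that $\lambda_p(D)$ depends only on the square class of $D$. So \eqref{Mlaw} and Lemma \ref{CD} give
\begin{equation}\label{Minv}
\Lambda_{m\xi}(m\phi)=\Lambda_\xi(\phi),\qquad m\in M(\Q).
\end{equation}

\subsection{Convergence}
For $\phi\in\Pi_\ell$, let $\|\phi\|_j$ be the largest supremum on $K_\infty$ of the derivatives of $\phi$ of order at most $j$, taken with respect to a fixed basis of the Lie algebra. Let $\Gamma_\infty$ be the upper triangular subgroup of $\SL_2(\Z)$. Write $a(\xi)$ for the first coordinate of $\xi$.

\begin{proposition}\label{Converge}
Fix $\phi_f\in\bigotimes_pI(\chi_p)$. There are constants $j$ and $B$ such that, for all $\phi_\infty\in\Pi_\ell$ and $\phi=\phi_\infty\otimes\phi_f$,
\[
\sum_{a(\xi)=0}|\Lambda_\xi(\phi)|+\sum_{\gamma\in\Gamma_\infty\backslash\SL_2(\Z)}\ \sum_{a(\xi)\neq0}|\Lambda_\xi(\gamma\phi)|\leq B\|\phi_\infty\|_j .
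\]
\end{proposition}

\begin{proof}
We may assume that $\phi_f$ is a pure tensor. The vectors $\gamma\phi_f$, for $\gamma\in\SL_2(\Z)$, form a finite set. They are all fixed by one open compact subgroup of $N(\A_f)$. So only those $\xi$ in a fixed lattice contribute.

We apply \eqref{One} and Lemma \ref{Bound} to the finite places, and Lemma \ref{CD} to $C(q(\xi))$. Since $\prod_p|q(\xi)|_p^{-1}=|q(\xi)|$, there is $A_1$ with
\[
|\Lambda_\xi(\gamma\phi)|\ll(1+\|\xi\|)^{A_1}\,|\cW_{\xi,\infty}(\gamma\phi_\infty)| .
\]

The integral \eqref{Jint} converges absolutely at the real place, and $I(\chi_\infty)$ has moderate growth. So there is $A_2$ such that $|\cW_{\xi,\infty}(\gamma\phi_\infty)|\ll\|\gamma\|^{A_2}\|\phi_\infty\|_0$, uniformly in $\xi$. For $Y\in\mathrm{Lie}(N)$ we have
\[
2\pi i\,\xi(Y)\,\cW_{\xi,\infty}(\gamma\phi_\infty)=\cW_{\xi,\infty}\big(\gamma\,(\Ad(\gamma^{-1})Y)\phi_\infty\big),
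\]
and $\|\Ad(\gamma^{-1})\|\ll\|\gamma\|^2$. Iterating $n$ times gives
\[
|\cW_{\xi,\infty}(\gamma\phi_\infty)|\ll(1+\|\xi\|)^{-n}\|\gamma\|^{A_2+2n}\|\phi_\infty\|_n .
\]
With $\gamma=1$ and $n$ large, this bounds the first sum.

For the second sum, choose the representatives $\gamma$ so that $\|\gamma\|$ is comparable to the norm of the bottom row. For $Y\in\mathrm{Lie}(ZZ')$,
\[
\cW_{\xi,\infty}(\gamma Y\phi_\infty)=2\pi i\,a(\xi)\,\eta_0(\Ad(\gamma)Y)\,\cW_{\xi,\infty}(\gamma\phi_\infty).
\]
The linear form $\eta_0\circ\Ad(\gamma)$ is the bottom row of $\gamma$, and $|a(\xi)|$ is bounded away from zero. Applying the previous bound to $Y^r\phi_\infty$, for $Y$ in a basis, we obtain
\[
|\cW_{\xi,\infty}(\gamma\phi_\infty)|\ll(1+\|\xi\|)^{-n}\|\gamma\|^{A_2+2n-r}\|\phi_\infty\|_{n+r}.
\]
Now take $n>A_1+56$ and then $r>A_2+2n+2$.
\end{proof}

\subsection{Automorphy}
For $\phi\in\Pi$ put
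\[
\Phi(g)=\sum_{\xi\in W(\Q)}\Lambda_\xi(g\phi).
\]
By Proposition \ref{Converge} the series converges absolutely and locally uniformly. By \eqref{Minv}, $\Phi$ is left invariant under $P(\Q)Z(\A)$. The coefficient $\Phi_a$ is the sum of the terms with $a(\xi)=a$.

\begin{proposition}\label{Modular}
The function $\Phi_0$ is left $\SL_2(\Q)$-invariant.
\end{proposition}

\begin{proof}
Write $\Phi_0=\sum_b\Phi_{0,b}$, where
\[
\Phi_{0,b}(g)=\sum_{c,d}\Lambda_{(0,b,c,d)}(g\phi).
\]
If $N_J(b)=0$, then $\Phi_{0,b}=0$ by Lemma \ref{Vanish}. The elements $\alpha_7^\vee(t)$, for $t\in\Q^\times$, normalize $\SL_2(\Q)$ and scale $N_J(b)$ by $t^{-1}$. So, by \eqref{Minv}, it suffices to treat $\Phi_{0,b}$ with $N_J(b)=1/4$.

By Propositions \ref{Unr} and \ref{RealFJ}, the product $\FJ_b^*=\bigotimes_v\FJ^*_{b,v}$ is a well-defined $(\SL_2\ltimes U)(\A)$-map from $\Pi$ to $\sigma\otimes\omega_b$. Put $\gamma_b=\prod_v\gamma_{b,v}$. Since $q(0,b,0,d)=d$, the identity \eqref{FJid} gives
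\[
\Lambda_{(0,b,0,d)}=\gamma_b\,(\mathcal F_d\otimes\ev_0)\circ\FJ_b^*\qquad(d\in\Q^\times).
\]
For $d=0$ the left side is zero by definition, and the constant terms of the forms in $\sigma$ are zero as well.

By \eqref{nx}, each $(0,b,c,d')$ is uniquely of the form $x_\beta(-y)(0,b,0,d)$, with $y\in J(\Q)$ and $d\in\Q$. Using \eqref{Minv}, we get
\[
\Phi_{0,b}(g)=\gamma_b\sum_{d\in\Q^\times}\sum_{y\in J(\Q)}(\mathcal F_d\otimes\ev_y)\big(\FJ_b^*(g\phi)\big)
=\gamma_b\,(\mathcal E\otimes\Theta)\big(\FJ_b^*(g\phi)\big).
\]
Here $\mathcal E=\sum_d\mathcal F_d$ is evaluation of a cusp form at the identity, and $\Theta=\sum_y\ev_y$. Both series converge absolutely and are bounded by continuous seminorms at the real place, so the identity holds on the completed tensor product. The functionals $\mathcal E$ and $\Theta$ are $\SL_2(\Q)$-invariant, and $\FJ_b^*$ is equivariant. The proposition follows.
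\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Since $\Phi_1(m(t)g)=\Phi_{1/t}(g)$, the series \eqref{Series} can be written as
\[
\varphi_\phi(g)=\sum_{a(\xi)=0}\Lambda_\xi(g\phi)+\sum_{\gamma\in\Gamma_\infty\backslash\SL_2(\Z)}\ \sum_{a(\xi)\neq0}\Lambda_\xi(\gamma g\phi).
\]
By Proposition \ref{Converge} it converges absolutely and locally uniformly. By Proposition \ref{Modular} and Theorem \ref{Conv}, $\varphi_\phi$ is left $G(\Q)$-invariant, and its constant term along $Z$ is $\Phi$. This gives the Fourier coefficients in part (2).

We have $\varphi_\phi(g)=\varphi_{g\phi}(1)$, and $\phi\mapsto\varphi_\phi(1)$ is continuous in $\phi_\infty$. So the map $\phi\mapsto\varphi_\phi$ is equivariant, and $\varphi_\phi$ is smooth and of uniform moderate growth. It has the infinitesimal character of $I(\chi_\infty)$. Thus it is an automorphic form.

Next we prove cuspidality. Let $R$ be a standard maximal $\Q$-parabolic subgroup, with unipotent radical $U_R$. It is defined by a dominant coweight $\varpi$ with $\langle\theta,\varpi\rangle>0$, so $Z\subset U_R$. The constant term of $\varphi_\phi$ along $U_R\cap N$ is the sum of $\Lambda_\xi(g\phi)$ over those $\xi$ that are supported on roots $\delta$ with $\langle\delta,\varpi\rangle=0$. Four such roots cannot add up to $2\theta$. So $q(\xi)=0$ and $\Lambda_\xi=0$ for all these $\xi$. Hence the constant term along $U_R$ is zero.

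Finally, choose $D<0$ with $C(D)\neq0$, and let $b$ be as in Lemma \ref{Nonvanish}. For $\xi=(0,b,0,D)$, every local factor of $\Lambda_\xi$ is nonzero. So the map $\phi\mapsto\varphi_\phi$ is nonzero.
\end{proof}

\subsection{Level one}
Here level one means invariance under $\prod_pK_p$, where $K_p$ is a hyperspecial subgroup of $G(\Q_p)$, equal to $G(\Z_p)$ for $p\notin S_0$.

\begin{proof}[Proof of Theorem \ref{LevelOne}]
Every $\chi_p$ is unramified and unitary, and $\epsilon(1/2,\tau)=(-1)^k=-1$. So Theorem \ref{Main} applies.

We claim that $I(\chi_p)$ is irreducible. Its Aubert dual is the tempered representation induced from a unitary unramified twist of the Steinberg representation of $M$. The parameter of the latter consists of a regular unipotent element of $E_7(\C)$ and a semisimple element of its reductive centralizer in $E_8(\C)$, which is $\SL_2(\C)$. Centralizers of semisimple elements in $\SL_2(\C)$ are connected, so the component group of the parameter is trivial. The claim now follows from the classification of tempered Iwahori-spherical representations by Kazhdan and Lusztig \cite{KL87}.

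Thus $\Pi$ is generated, topologically at the real place, by the coordinates of $\phi_\ell$ tensored with the $K_p$-fixed vectors. Their images form a nonzero $V_\ell$-valued cusp form $\varphi$ of level one. It is killed by $\mathcal D_\ell$, and it is a Hecke eigenform with the Satake parameters of the $I(\chi_p)$.

In the dual group, $\nu$ is the coroot of the $\SL_2(\C)$ that centralizes $E_7(\C)$, and the trivial representation of $M^1$ corresponds to the principal $\SL_2$ in $E_7(\C)$. So the Satake parameters are those given by \eqref{Arthur}. Under $\SL_2\times E_7$,
\[
248=(3,1)\oplus(2,56)\oplus(1,133).
\]
Under the principal $\SL_2$ of $E_7$, the $56$ has summands of dimensions $10,18,28$, and the $133$ has summands of dimensions $3,11,15,19,23,27,35$. This gives the $L$-function, and it shows that the Satake parameters are not unitary.
\end{proof}

\end{document}
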